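\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\cF}{\mathcal F}\newcommand{\cY}{\mathcal Y}\newcommand{\cN}{\mathcal N}
\newcommand{\La}{\Lambda}\newcommand{\e}{\mathrm e}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}\newtheorem{hyp}[thm]{Assumption}
\numberwithin{equation}{section}

\begin{document}
\title[Landau Hamiltonians with Bernoulli disorder]
{Scale-free unique continuation and localization for Landau Hamiltonians with Bernoulli disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

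\begin{abstract}
We prove Anderson localization and dynamical localization at the Landau band edges for alloy type potentials with an arbitrary bounded, non-degenerate single site distribution, for instance a Bernoulli one. The magnetic field need not be strong and the flux need not be rational. This yields quantum Hall plateaus for Bernoulli disorder. We also prove localization at the bottom of the spectrum in a constant magnetic field in three dimensions.

The multiscale analysis of Bourgain and Kenig does not cover these models, because magnetic eigenfunctions can decay like Gaussians. We replace its Wegner estimate by one which compares the influence of the impurities with the tail of the resonant state itself. The comparison comes from a local scale-free unique continuation principle.
\end{abstract}
\maketitle

\section{Introduction}

This paper has two subjects: quantitative unique continuation in a magnetic field, and localization for random potentials whose distribution has no regularity. The first is the tool for the second.

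We begin with an informal account. Consider an electron in the plane in a constant magnetic field $b>0$. For every unit square toss a coin to decide whether the potential on it is $0$ or $\lambda$, where $0<\lambda<2b$. Each Landau level $E_n=(2n+1)b$ broadens into a band with edges $E_n$ and $E_n+\lambda$. The usual explanation of the integer quantum Hall effect rests on the localization of the states near these edges. We prove this localization for every $n$, every $b$ and every bias of the coin. At the lower edges the squares may be replaced by any non-negative bump, however small its support. The coin may be replaced by any bounded random variable which is not constant. The precise statement is Theorem \ref{t:main}.

The analytic input concerns a solution $\psi$ of a magnetic Schr\"odinger equation near a set $X$. Up to a doubly exponentially small remainder, the mass of $\psi$ on $X$ is bounded by a constant times its mass on small balls which are spread evenly over a neighbourhood of $X$. The constant depends neither on the size of $X$ nor on the speed at which $\psi$ decays across $X$.
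\medskip

We turn to earlier work. Localization for random Landau Hamiltonians was proved by Combes and Hislop \cite{CH} and by Wang \cite{Wa}. Germinet, Klein and Schenker \cite{GKS1,GKS2}, building on \cite{BES}, showed that the Hall conductance is constant in the localized regime and that localization fails somewhere in each band. Wegner estimates for bumps of small support are in \cite{CHKR,PT}, and Lifshitz tails in \cite{Er,KR}. The localization proofs in this line of work need a single site distribution which is at least (log-)H\"older continuous.

Without magnetic field, Bernoulli disorder was treated by Bourgain and Kenig \cite{BK}. Their result was extended to Poisson potentials in \cite{GHK}, to all bounded non-degenerate distributions in \cite{GK}, and to internal band edges in \cite{ST}. For lattice models see \cite{DS,LZ,Im}. As far as we know, localization for the Landau Hamiltonian with a Bernoulli alloy type potential has remained open. There are two obstacles.
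\begin{itemize}
\item The Wegner estimate of \cite{BK,GK} uses a lower bound $\exp(-Cr^{\beta}\log r)$ for eigenfunctions at distance $r$. The induction closes if $\beta<(1+\sqrt3)/2$, and without field one has $\beta=4/3$. In a constant field there are Gaussian eigenfunctions, so $\beta\ge2$.
\item An impurity-free disc of radius $r$ has probability $\e^{-cr^2}$ and carries a state within $\e^{-c'br^2}$ of the Landau level, cf.\ \cite{Er}. Hence the spectral edge in a box of side $\ell$ is lifted only by a power of $1/\ell$, possibly a large one. The usual Combes--Thomas estimate then gives no decay across the box.
\end{itemize}

We remove the first obstacle with the \emph{dominating boxes} of Rojas-Molina and Veseli\'c \cite{RV}. They observed that it suffices to apply unique continuation on boxes which carry a definite share of the mass of their surroundings, and that this gives estimates independent of the size of the system. We localize their argument to a layer. It then shows that the free impurities in a thin shell around a resonance influence it much more than all free impurities further out. So every shell offers a new chance to destroy the resonance. The exponent $\beta$ affects only constants, and any finite value would do. Free sites are taken from \cite{BK}. The idea of removing resonant eigenvalues one at a time, through the site of largest influence, appears in Imbrie's work \cite{Im} on lattice potentials with many values.

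The second obstacle is removed by an improved Combes--Thomas estimate at a Landau level, Lemma \ref{l:CT}. We combine it with the spectral inequality of Pfeiffer and T\"aufer \cite{PT}, which has recently been extended to higher dimensions in \cite{OT}.
\medskip

Section \ref{s:ucp} states the unique continuation estimates, whose proofs are deferred to Section \ref{s:ucpproof} and the Appendix. Section \ref{s:results} states the results on random operators. These are proved in Sections \ref{s:wegner} to \ref{s:initial}.

\section{Scale-free unique continuation principle}\label{s:ucp}

Let $d\ge2$, let $A\colon\RR^d\to\RR^d$ be linear, and let
\[
H=(-i\nabla-A)^2+V,\qquad \|V\|_\infty+|E|\le K,
\]
with real $V$ and $E$. Fix $\delta\in(0,1/2]$. We write $|\cdot|$ for the maximum norm, which also defines $\dist$, and $B(z,\delta)$ for a Euclidean ball. For $X\subset\ZZ^d$ put
\[
X^{+r}=\{y\in\ZZ^d:\dist(y,X)\le r\},\qquad \La_r(x)=\{x\}^{+r},\qquad \La_r=\La_r(0).
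\]
A set of sites is identified with the union of the unit cubes centred at them. Thus $\chi_X$ is a function on $\RR^d$. We write $\|\phi\|_X=\|\chi_X\phi\|_{L^2}$ and $\|\phi\|_x=\|\phi\|_{\{x\}}$.

Two standard facts are used throughout. Let $\partial X=X^{+2}\cap(\ZZ^d\setminus X)^{+2}$. There is a smooth cutoff $\eta_X$, equal to one on $X$ and supported in $X^{+1}$, for which the gauge invariant Caccioppoli inequality gives
\begin{equation}\label{e:comm}
\|[H,\eta_X]\phi\|\le C\big(\|\phi\|_{\partial X}+\|(H-E)\phi\|_{\partial X}\big).
\end{equation}
The diamagnetic inequality gives the Hilbert--Schmidt bound
\begin{equation}\label{e:HS}
\|\chi_x\,1_{(-\infty,E+16]}(H)\|_2\le C,
\end{equation}
also for Dirichlet restrictions of $H$ to cubes.

\begin{thm}\label{t:ucp}
There is $R_0=R_0(d,A,K,\delta)$ with the following property. Let $R\ge R_0$ be an integer, let $X\subset\ZZ^d$ be finite, and put $\hat X=X^{+2R^4}$. Let $F\subset\ZZ^d$ satisfy $\hat X\subset F^{+R}$. If $\psi\in H^2(\hat X)$ and $(H-E)\psi=0$ on $\hat X$, then
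\[
\|\psi\|_X^2\le \e^{R^7}\sum_{z\in F\cap\hat X}\|\psi\|^2_{B(z,\delta)}+\exp(-2^R)\,\|\psi\|_{\hat X}^2 .
\]
\end{thm}

In contrast to \cite[Theorem 2.1]{RV}, no boundary condition is imposed. The price is the remainder term. The local estimate behind the theorem is the following one. We have not optimized the exponents.

\begin{lem}\label{l:local}
For $R\ge R_0$, $s\ge R^5$, $z\in\ZZ^d$ and $\psi\in H^2(\La_{R^2}(z))$,
\[
\|\psi\|_{\La_R(z)}\le \e^{Rs}\big(\|\psi\|_{B(z,\delta)}+\|(H-E)\psi\|_{\La_{R^2}(z)}\big)+\e^{-s}\|\psi\|_{\La_{R^2}(z)} .
\]
\end{lem}

\section{Application to magnetic alloy type models}\label{s:results}

\subsection{The model}
Let $V_0$ be bounded and real, and let
\[
H_\omega=(-i\nabla-A)^2+V_0+\sum_{j\in\ZZ^d}\omega_ju_j,\qquad u_j=u(\cdot-j),\qquad U=\sum_ju_j .
\]

\begin{hyp}\label{h}
The function $u$ is measurable and satisfies
\[
\delta\chi_{B(0,\delta)}\le u\le\delta^{-1}\chi_{B(0,1/\delta)}.
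\]
The $\omega_j$ are independent with a common distribution $\mu$ on $[0,1]$, which is not a point mass.
\end{hyp}

We fix $\rho>0$ such that
\begin{equation}\label{e:rho}
\mu(J)\le1-\rho\quad\text{for every interval $J$ of length at most $\rho$.}
\end{equation}
Nothing else about $\mu$ enters the estimates. Constants $C,c>0$ and the phrase ``$\ell$ is large'' may depend on $d,A,\delta,\rho,\|V_0\|_\infty$ and a bound for $|E|$.

\begin{dfn}
$H_\omega$ is \emph{localized} in a compact interval $I$ if the following hold.
\begin{enumerate}[(L1)]
\item Almost surely the spectrum in $I$ is pure point, the eigenvalues in $I$ have finite multiplicity, and their eigenfunctions satisfy $\|\psi\|_x\le C_\psi\e^{-m|x|}$ with a non-random $m>0$.
\item There are $C',\zeta>0$ such that for all $x,y\in\ZZ^d$
\[
\EE\sup_{|f|\le1}\|\chi_x(f1_I)(H_\omega)\chi_y\|_2\le C'\e^{-|x-y|^\zeta},
\]
where the supremum is over Borel functions.
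\end{enumerate}
\end{dfn}

\subsection{Localization at the Landau band edges}

\begin{thm}\label{t:main}
Let Assumption \ref{h} hold with $0\in\supp\mu$. Let $V_0=0$, $b>0$ and $E_n=(2n+1)b$ for $n\ge0$. In each of the following cases $H_\omega$ is localized in a neighbourhood of $E_*$.
\begin{enumerate}[(a)]
\item $d=2$, $A=(0,bx_1)$, $E_*=E_n$, and either $n=0$ or $\|U\|_\infty<2b$.
\item $d=2$, $A=(0,bx_1)$, $U$ is a constant $\lambda<2b$, $1\in\supp\mu$, and $E_*=E_n+\lambda$.
\item $d=3$, $A=(0,bx_1,0)$, and $E_*=b$.
\end{enumerate}
\end{thm}

The condition $\|U\|_\infty<2b$ says that the intervals $[E_n,E_n+\|U\|_\infty]$, which contain the spectrum for $d=2$, are disjoint. In all three cases $E_*$ belongs to the almost sure spectrum, by the usual Weyl sequence argument.

Put $P_E=1_{(-\infty,E]}(H_\omega)$, and let $\cN(E)=\EE\|\chi_0P_E\|_2^2$ be the integrated density of states. A jump of $\cN$ is an almost sure eigenvalue of infinite multiplicity. So $\cN$ is continuous near $E_*$ by (L1). It is not constant there, that is, the localized states have positive density.

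We recall two facts about the Hall conductance $\sigma_H(E)$, in its natural normalization, from \cite{BES,GKS1,GKS2}. First, suppose that on an interval $\cN$ is continuous and $\EE\|\chi_xP_E\chi_0\|_2$ decays faster than every power of $|x|$, uniformly in $E$. Then $\sigma_H$ is a constant integer on that interval. Second, if $\|U\|_\infty<2b$, this decay holds in the gap below $E_n$, and $\sigma_H=n$ there. Together with (L1) and (L2) they give the plateaus.

\begin{cor}
In case \textup{(a)} let $\|U\|_\infty<2b$. For every $n$ there is $\epsilon>0$ such that $\sigma_H=n$ on $[E_n-\epsilon,E_n+\epsilon]$, while $\cN(E_n+\epsilon)>\cN(E_n-\epsilon)$. In case \textup{(b)} the same holds around $E_n+\lambda$, with the value $n+1$.
\end{cor}

As in \cite{GKS1,GKS2}, the same two facts show that $H_\omega$ is not localized in a whole band.

\subsection{A finite volume criterion}
The following notion involves no boundary condition, so edge states play no role in it.

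\begin{dfn}
A site $x$ is \emph{$(\ell,m)$-good} for $H$ at energy $E$ if for all $\phi\in H^2(\La_\ell(x))$
\[
\|\phi\|_x\le \e^{-m\ell}\|\phi\|_{\La_\ell(x)}+\e^{\ell}\|(H-E)\phi\|_{\La_\ell(x)} .
\]
\end{dfn}

For $H_\omega$ this is a closed condition on $E$ and finitely many $\omega_j$.

\begin{thm}\label{t:crit}
Let $d\ge2$ and let Assumption \ref{h} hold. Put $\alpha=224(2d+3)$ and $p=\alpha d+1$. Let $I$ be a compact interval and $L_0$ a large integer. Suppose that for all $E\in I$ and $x\in\ZZ^d$, with probability at least $1-L_0^{-p}$, the site $x$ is $(L_0,L_0^{-1/2})$-good at $E$ for every choice of the values $\omega_j\in[0,1]$, $j\in(2\ZZ)^d$. Then $H_\omega$ is localized in $I$.
\end{thm}

\subsection*{Open question}
The intervals in Theorem \ref{t:main} are small. For regular distributions and strong fields, most of each band is localized \cite{CH,Wa}. We do not prove this for Bernoulli disorder. In that regime a single impurity can move many eigenvalues across $E$, so there need not be any free sites.

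\section{Wegner estimate}\label{s:wegner}

Let $\ell$ be a large integer, $\ell^{-1/2}\le m\le1$ and $m'=m-\ell^{-3/4}$. We use the parameters
\begin{gather*}
R=\ell^2,\quad W=\ell^{16},\quad N=W^{2d+1},\quad R_1=NW^2,\quad S=R_1^7,\quad L=S^2=\ell^\alpha,\\
\Gamma=\e^{8\ell},\qquad q=\e^{-\ell^{15}},\qquad \gamma=q^{-1/2}.
\end{gather*}
Fixed powers of $L$ are negligible against $\e^\ell$. Fixed powers of $\Gamma$ and of $\e^{R^7}$ are negligible against $\gamma$.

\begin{lem}\label{l:decay}
Let $X$ be a finite set of $(\ell,m)$-good sites, $\phi\in H^2(X^{+\ell})$ and $x\in X$. Then
\[
\|\phi\|_x\le\max_{y\in X^{+\ell}\setminus X}\e^{-m'|x-y|}\|\phi\|_y+2\e^\ell\|(H-E)\phi\|_{X^{+\ell}} .
\]
\end{lem}

\begin{proof}
We have $(2\ell+1)^{d/2}\e^{-m\ell}\le\e^{-m'\ell}\le1/2$. Hence some $x'\in\La_\ell(x)$ satisfies
\[
\|\phi\|_x\le\e^{-m'\ell}\|\phi\|_{x'}+\e^\ell\|(H-E)\phi\|_{X^{+\ell}}.
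\]
Iterate as long as the new site lies in $X$. Reaching $y$ takes at least $|x-y|/\ell$ steps. If the iteration never stops, the first term tends to zero.
\end{proof}

\begin{thm}\label{t:wegner}
Let $H$ be deterministic, let $F,Y\subset\La_L$, and put $H^\tau=H+\sum_{j\in F}\tau_ju_j$. Assume:
\begin{enumerate}[(i)]
\item $Y$ is covered by $\ell$ cubes of the form $\La_{13\ell}(y)$;
\item $\La_{L-R}\subset F^{+R}$;
\item for every $\tau\in[0,1]^F$, all sites of $\La_L\setminus Y$ are $(\ell,m)$-good for $H^\tau$ at $E$.
\end{enumerate}
Let the $\tau_j$ be independent with distribution $\mu$. Then with probability at least $1-\e^{-2\ell}$,
\begin{equation}\label{e:nonres}
\|\phi\|\le\e^{3S}\|(H^\tau-E)\phi\|\quad\text{for all $\phi\in H^2(\RR^d)$ supported in $\La_{L-6\ell S}$.}
\end{equation}
\end{thm}

The proof occupies the rest of this section.

\subsection{A non-resonant comparison operator}
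The numbers $|y|$, $y\in Y$, lie in $\ell$ intervals of length $26\ell$. So there is an integer $r_*\in[L-5\ell S,L]$ such that none of them lies in $[r_*-S,r_*]$. Put
\[
\La=\La_{r_*},\qquad Z=Y\cap\La,\qquad Z'=\La\setminus\La_{r_*-\ell}.
\]
From now on $H^\tau$ is restricted to $\La$ with Dirichlet boundary conditions. Lemma \ref{l:decay} with $X=\La\setminus(Z\cup Z')$ gives, for $\phi$ in its domain,
\begin{equation}\label{e:apriori}
\|\phi\|\le\e^{2\ell}\big(\|\phi\|_{Z\cup Z'}+\|(H^\tau-E)\phi\|\big).
\end{equation}
If $Z$ is empty, this proves \eqref{e:nonres}. Otherwise put $h(x)=\dist(x,Z)$ and define the shells
\[
F_n=\{j\in F: nW<h(j)\le(n+1)W\},\qquad n=1,\dots,N .
\]
We condition on the variables outside the shells and include them in $H$.

If $W/2\le h(x)\le(N+2)W$, the cube $\La_{W/8}(x)$ lies in $\La\setminus(Z\cup Z')$. For such $x$, Lemma \ref{l:decay} with $X=\La_{W/8-\ell}(x)$ gives
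\begin{equation}\label{e:D}
\|\phi\|_x\le q^3\|\phi\|_{\La_{W/8}(x)}+2\e^\ell\|(H^\tau-E)\phi\|_{\La_{W/8}(x)} .
\end{equation}

\begin{lem}\label{l:t}
There is $t\in[1,2]$ such that for all $\tau$ the resolvent
\[
G^\tau=(H^\tau+t\chi_{Z\cup Z'}-E)^{-1}
\]
exists and satisfies $\|G^\tau\|\le C\e^{7\ell}$.
\end{lem}

\begin{proof}
First let $\tau=0$. Let $\phi$ be a normalized eigenfunction of $H^0+t\chi_{Z\cup Z'}$ with eigenvalue within $\e^{-5\ell}$ of $E$. By \eqref{e:apriori}, $\|\phi\|_{Z\cup Z'}\ge\e^{-2\ell}/6$. The ordered eigenvalues are non-decreasing in $t$. By the Hellmann--Feynman formula, each of them stays within $\e^{-5\ell}$ of $E$ on a $t$-interval of length at most $72\e^{-\ell}$. By \eqref{e:HS} only $CL^d$ eigenvalues matter. So some $t\in[1,2]$ has $\|G^0\|\le\e^{5\ell}$.

Now let $g=(H^\tau+t\chi_{Z\cup Z'}-E)\phi$. On the support of $H^\tau-H^0$ we can use \eqref{e:D}. This gives
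\[
\|\phi\|\le\e^{5\ell}\big(\|g\|+\|(H^\tau-H^0)\phi\|\big)\le\e^{5\ell}\big(C\e^{2\ell}\|g\|+q\|\phi\|\big).
\]
The last term can be absorbed, and the operator is self-adjoint.
\end{proof}

Let $f\in L^2(Z)$, $\psi=G^\tau f$ and $3W/4\le r\le(N+1)W$. With $\eta=\eta_{\{h\le r\}}$ we have $(1-\eta)\psi=-G^\tau[H^\tau,\eta]\psi$. Hence \eqref{e:comm} and \eqref{e:D} give
\begin{equation}\label{e:tail}
\|\psi\|_{\{h>r+3\}}\le q^2\|\psi\|_{\{|h-r|\le W/4\}} .
\end{equation}

\subsection{Each shell dominates the following ones}
Let $\tau^{(n)}$ equal $\tau$ on $F_1\cup\dots\cup F_{n-1}$ and zero on the other shells. Put
\[
G_n=G^{\tau^{(n)}},\qquad U_n=\sum_{j\in F_n\cup\dots\cup F_N}u_j,\qquad \epsilon_n=\e^{-S}(q/2)^n\ge\e^{-2S}.
\]
On $L^2(Z)$ define the self-adjoint operators
\[
Q^\tau=1-t\chi_ZG^\tau\chi_Z,\qquad Q_n=Q^{\tau^{(n)}},\qquad T_n=\chi_ZG_nU_nG_n\chi_Z+\epsilon_n .
\]
The Birman--Schwinger operator $Q^\tau$ detects resonances. The operator $T_n$ measures the influence of the shells which have not yet been revealed.

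Suppose that $\tau$ agrees with $\tau^{(n)}$ on the first $n-1$ shells. Then $v=H^\tau-H^{\tau^{(n)}}$ satisfies $0\le v\le U_n$, and
\[
G_n-G^\tau=G^\tau vG_n=G_n(v-vG^\tau v)G_n.
\]
By Lemma \ref{l:t},
\begin{equation}\label{e:compare}
\|U_n^{1/2}G^\tau f\|\le\Gamma\|U_n^{1/2}G_nf\|,\qquad -\Gamma T_n\le Q^\tau-Q_n\le\Gamma T_n .
\end{equation}

For $n<N$ apply \eqref{e:tail} with $r=(n+\frac12)W$. Estimate its right side by Theorem \ref{t:ucp} with $X=\{|h-r|\le W/4\}$. Since $2R^4<W/4$, only sites of $F_n$ occur. Using \eqref{e:compare} and $\exp(-2^R)\le\epsilon_n$, we obtain for all $f\in L^2(Z)$
\begin{equation}\label{e:key}
\begin{split}
\|U_{n+1}^{1/2}G^\tau f\|^2&\le Cq^4\Gamma^2\big(\e^{R^7}\|U_n^{1/2}G_nf\|^2+\exp(-2^R)\|f\|^2\big)\\
&\le\tfrac q2\la f,T_nf\ra .
\end{split}
\end{equation}
This is the central estimate. Together with \eqref{e:tail} for $r=3W/4$ it yields
\begin{equation}\label{e:T}
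T_{n+1}\le qT_n,\qquad T_1\le q .
\end{equation}

\subsection{Counting the surviving resonances}
Put $\Theta_n=T_n^{-1/2}Q_nT_n^{-1/2}$. This operator is a compact perturbation of the constant $\epsilon_n^{-1}>\gamma$. Let $\Pi_n$ be its spectral projection for $[-\gamma,\gamma]$, and let $\nu_n$ be the rank of $\Pi_n$. These objects depend only on the first $n-1$ shells.

\begin{lem}\label{l:start}
We have $\nu_1\le C\ell W^d$. If $\nu_N=0$, then \eqref{e:nonres} holds.
\end{lem}

\begin{proof}
On a space of dimension $\nu_1$ we have $\la f,Q_1f\ra\le\gamma\la f,T_1f\ra\le\frac12\|f\|^2$. For such $f$ the function $\psi=G_1f$ satisfies $\|f\|\le4\|\psi\|$. Let $P$ be the spectral projection of $G_1^{-1}$ for $[-16,16]$. Then $\|(1-P)\psi\|\le\frac14\|\psi\|$. By \eqref{e:tail},
\[
\|\chi_{\{h\le W\}}P\psi\|\ge\tfrac12\|\psi\|.
\]
Thus $\nu_1\le4\|\chi_{\{h\le W\}}P\|_2^2\le C\ell W^d$, by \eqref{e:HS} and (i).

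If $\nu_N=0$, then by \eqref{e:compare} the operator $T_N^{-1/2}Q^\tau T_N^{-1/2}$ has an inverse of norm at most one. Hence $\|(Q^\tau)^{-1}\|\le\e^{2S}$. A function $\phi$ as in \eqref{e:nonres} vanishes on $Z'$. With $g=(H^\tau-E)\phi$ it therefore satisfies
\[
\phi=G^\tau g+tG^\tau\chi_Z\phi,\qquad Q^\tau\chi_Z\phi=\chi_ZG^\tau g.
\]
This gives \eqref{e:nonres}.
\end{proof}

\begin{lem}\label{l:pin}
For $n<N$ we have $\nu_{n+1}\le\nu_n$. If $\nu_{n+1}=\nu_n$, then for every unit vector $e$ in the range of $\Pi_n$ the function $f=T_n^{-1/2}e$ satisfies
\begin{equation}\label{e:pin}
|\la f,Q_{n+1}f\ra|\le6\Gamma^2q^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Put $\Theta'=T_n^{-1/2}Q_{n+1}T_n^{-1/2}$, so that $\|\Theta'-\Theta_n\|\le\Gamma$. Let $\mathcal E$ be the spectral subspace of $\Theta'$ for $[-\gamma q,\gamma q]$. By \eqref{e:T},
\[
Q_{n+1}-\gamma T_{n+1}\ge Q_{n+1}-\gamma qT_n,\qquad Q_{n+1}+\gamma T_{n+1}\le Q_{n+1}+\gamma qT_n .
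\]
By the min-max principle, $\Theta_{n+1}$ has at most as many eigenvalues $\le\gamma$ as $\Theta'$ has eigenvalues $\le\gamma q$. It has at least as many eigenvalues $<-\gamma$ as $\Theta'$ has eigenvalues $<-\gamma q$. Hence $\nu_{n+1}\le\dim\mathcal E$.

For $w\in\mathcal E$ we have $\|\Theta_nw\|\le2\Gamma\|w\|$, and so $\|(1-\Pi_n)w\|\le2\Gamma\gamma^{-1}\|w\|$. Thus $\Pi_n$ is injective on $\mathcal E$, and $\dim\mathcal E\le\nu_n$.

If $\nu_{n+1}=\nu_n$, then $\Pi_n$ maps $\mathcal E$ onto its whole range. Write $e=w-w'$ with $w\in\mathcal E$ and $w'=(1-\Pi_n)w$. Then $\|w\|\le2$, $\|w'\|\le4\Gamma/\gamma$ and $\la e,\Theta_nw'\ra=0$. Therefore
\[
|\la e,\Theta'e\ra|\le\|\Theta'w\|+\|(\Theta'-\Theta_n)w'\|\le2\gamma q+4\Gamma^2/\gamma .\qedhere
\]
\end{proof}

\begin{lem}\label{l:kill}
Let $n<N$. Fix the variables in the first $n-1$ shells and suppose that $\nu_n>0$. Then $\nu_{n+1}<\nu_n$ with probability at least $\theta=\rho\,(2W+1)^{-d}$.
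\end{lem}

\begin{proof}
Let $e$ be a normalized eigenvector of $\Theta_n$ in the range of $\Pi_n$. Put $f=T_n^{-1/2}e$ and $\psi=G_nf$. Then $\la f,T_nf\ra=1$, and by \eqref{e:T}
\[
\|Q_nf\|\le\gamma\|T_nf\|\le\gamma\|T_n\|^{1/2}\le1 .
\]

\emph{Step 1: the regularization $\epsilon_n$ is negligible.} Start at $y\in Z$ and move along a coordinate direction. By (i), $h$ exceeds $(N+1)W$ within $5\ell NW$ steps. By (ii) there is therefore $z\in F_N$ with $|z-y|\le R_1$. The cube $\La_{R_1^2}(z)$ lies in $\La\setminus Z'$, where $(H^{\tau^{(n)}}-E)\psi=Q_nf$. Moreover $\|\psi\|_{B(z,\delta)}\le C\|U_n^{1/2}\psi\|\le C$. Lemma \ref{l:local} with $s=R_1^5$ gives
\[
\|\psi\|_y\le C\e^{R_1^6}+\e^{-R_1^5}\Gamma\|f\| .
\]
Since $f=Q_nf+t\chi_Z\psi$, summation over $y\in Z$ yields $\|f\|\le\e^{2R_1^6}$. Hence $\epsilon_n\|f\|^2\le1/2$, and so $\|U_n^{1/2}\psi\|^2\ge1/2$.

\emph{Step 2: a dominating site.} By \eqref{e:key}, the shell $F_n$ contributes at least $1/4$ to $\|U_n^{1/2}\psi\|^2$. Choose $k\in F_n$ for which $\|u_k^{1/2}\psi\|$ is largest. Then $\|u_k^{1/2}\psi\|\ge L^{-d}$. Put $D=F_n\cap\La_W(k)$. Neither $f$ nor $D$ depends on the variables in $F_n$.

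Now let $\tau$ be arbitrary on $F_n$ and zero on the later shells. Put $\psi^\tau=G^\tau f$ and $\beta_j(\tau)=\|u_j^{1/2}\psi^\tau\|$. The resolvent identity reads
\[
\psi=\psi^\tau+G_n\sum_{j\in D}\tau_ju_j\psi^\tau+G_n\sum_{j\in F_n\setminus D}\tau_ju_j\psi^\tau .
\]
By \eqref{e:compare} the last term has norm at most $\Gamma^2$. It solves the homogeneous equation on $\La_{W/4}(k)$, so \eqref{e:D} applies to it on $\supp u_k$. Hence
\[
L^{-d}\le\Gamma\Big(\sum_{j\in D}\beta_j(\tau)^2\Big)^{1/2}+Cq^3\Gamma^2 .
\]
Thus for every $\tau$ there is $j\in D$ with $\beta_j(\tau)\ge\Gamma^{-2}$.

\emph{Step 3: changing one variable.} If $\tau$ and $\tau'$ differ only at $j$, the resolvent identity gives $\beta_j(\tau)\le\Gamma\beta_j(\tau')$. Let $\Omega_j$ be the event that $\beta_j\ge\Gamma^{-3}$ for all values $\tau_j\in[0,1]$. It does not depend on $\tau_j$. By Step 2 the events $\Omega_j$, $j\in D$, cover the whole space. So $\PP(\Omega_j)\ge(2W+1)^{-d}$ for some $j$. On $\Omega_j$,
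\[
\partial_{\tau_j}\la f,Q^\tau f\ra=t\beta_j(\tau)^2\ge\Gamma^{-6}.
\]
Hence \eqref{e:pin} confines $\tau_j$ to an interval of length $12\Gamma^8q^{1/2}<\rho$. By \eqref{e:rho}, inequality \eqref{e:pin} fails with probability at least $\rho\,\PP(\Omega_j)$. Now apply Lemma \ref{l:pin}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t:wegner}]
Put $\Xi_n=\e^{\nu_n}1_{\{\nu_n>0\}}$. Lemmas \ref{l:pin} and \ref{l:kill} give $\EE\,\Xi_{n+1}\le(1-\theta/2)\,\EE\,\Xi_n$. Therefore
\[
\PP(\nu_N>0)\le\exp\big(C\ell W^d-(N-1)\theta/2\big)\le\e^{-2\ell},
\]
because $N\theta\ge cW^{d+1}$. Lemma \ref{l:start} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{t:crit}}

\subsection{From one scale to the next}

\begin{lem}\label{l:step}
In the situation of Theorem \ref{t:wegner}, inequality \eqref{e:nonres} implies that the origin is $(L,m-2\ell^{-3/4})$-good for $H^\tau$ at $E$.
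\end{lem}

\begin{proof}
Let $\phi\in H^2(\La_L)$. Put $y(r)=\|\phi\|_{\La_r}$, $g=\|(H^\tau-E)\phi\|_{\La_L}$ and $L'=L-6\ell S$. Suppose that $0\le r<r'\le L'$ are integers and that no site of $Y$ has $r<|x|\le r'$. We claim that
\begin{equation}\label{e:layer}
y(r)\le\min\{1,\e^{8S-m'(r'-r)}\}\,y(r')+\e^{4S}g .
\end{equation}
This is trivial unless $m'(r'-r)>8S$. In that case put $s=r+\lceil4S/m'\rceil$. By \eqref{e:nonres} for $\eta_{\La_s}\phi$ and by \eqref{e:comm},
\[
y(r)\le C\e^{3S}(g+\|\phi\|_{\partial\La_s}).
\]
Lemma \ref{l:decay} with $X=\{r<|x|\le r'-\ell\}$ gives, for $x\in\partial\La_s$,
\[
\|\phi\|_x\le\e^{2-4S}y(r)+\e^{4S+\ell+3-m'(r'-r)}y(r')+2\e^\ell g .
\]
Inserting this and absorbing the term with $y(r)$ proves \eqref{e:layer}.

By (i), there are at most $\ell+1$ disjoint intervals $(r,r']$ of this kind whose total length is at least $L'-27\ell^2$. Since $y$ is non-decreasing, \eqref{e:layer} yields
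\[
y(0)\le\e^{8S(\ell+1)-m'(L'-27\ell^2)}y(L)+(\ell+1)\e^{4S}g .
\]
The claim follows because $L=S^2$.
\end{proof}

\subsection{Free sites}
Fix $E\in I$. Put $L_{k+1}=L_k^\alpha$, $m_0=L_0^{-1/2}$ and $m_{k+1}=m_k-2L_k^{-3/4}$. Then $m_k\ge m_0/2$ and $m_k\ge L_k^{-1/2}$. Starting from $\cF_0=(2\ZZ)^d$, define random sets recursively.
\begin{itemize}
\item $\cY_k$ is the set of sites which fail to be $(L_k,m_k)$-good at $E$ for some configuration in $[0,1]^{\ZZ^d}$ that agrees with $\omega$ outside $\cF_k$.
\item $\cF_{k+1}=\{j\in\cF_k:\dist(j,\cY_k)>3L_{k+1}\}$.
\end{itemize}
Two properties follow by induction. First, the event $\{j\in\cF_k\}$ depends only on $\omega$ in $\La_{4L_k}(j)$, and $\{x\in\cY_k\}$ only on $\omega$ in $\La_{6L_k}(x)$. Second, changing $\omega$ on $\cF_k$ changes none of the sets $\cF_i,\cY_i$ with $i\le k$.

\begin{lem}\label{l:msa}
For all $k\ge0$ and $x\in\ZZ^d$ we have $\PP(x\in\cY_{k+1})\le\e^{-L_k}$.
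\end{lem}

\begin{proof}
Assume that $\PP(y\in\cY_i)\le L_i^{-p}$ for all $y$ and all $i\le k$. For $k=0$ this is the hypothesis of the theorem. Since $\e^{-L_k}\le L_{k+1}^{-p}$, the assertion carries the induction forward. Write $\ell=L_k$, $L=L_{k+1}$, and take $x=0$.

If $\cY_k\cap\La_L$ is empty, then $0\notin\cY_{k+1}$ by Lemma \ref{l:decay}, since $\cF_{k+1}\subset\cF_k$. Otherwise $\cF_{k+1}$ does not meet $\La_{2L}$. So in either case $0\in\cY_{k+1}$ implies that the origin is not $(L,m_{k+1})$-good for $H_\omega$ itself.

Let $F=\cF_k\cap\La_L$ and $Y=\cY_k\cap\La_L$. Condition (iii) of Theorem \ref{t:wegner} holds by construction. If (i) fails, then $Y$ contains $\ell$ sites at mutual distances larger than $13\ell$. By independence this has probability at most $((2L+1)^d\ell^{-p})^\ell\le\e^{-2\ell}$.

For $j\in(2\ZZ)^d$ we have
\[
\PP(j\notin\cF_k)\le\sum_{i<k}(7L_{i+1})^dL_i^{-p}\le\tfrac12.
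\]
Every cube $\La_R(y)$ contains at least $c\ell^2$ even sites at mutual distances larger than $8\ell$. So (ii) fails with probability at most $(2L+1)^d2^{-c\ell^2}\le\e^{-2\ell}$.

Finally, the event that the pair $(F,Y)$ takes a given value does not depend on $(\omega_j)_{j\in F}$. We may therefore condition on all other variables and apply Theorem \ref{t:wegner} and Lemma \ref{l:step}. Altogether $\PP(0\in\cY_{k+1})\le3\e^{-2\ell}$.
\end{proof}

\subsection{Elimination of the energy}
We use a spectral reduction of the kind found in \cite{BK,GK}. Put $m=m_0/2$ and $M_k=L_{k+1}^3$. A \emph{solution at $E'$} is a function $\psi\in H^2_{\rm loc}$ with $H_\omega\psi=E'\psi$. If $y$ is $(\ell,m)$-good at $E$ and $|E-E'|\le\e^{-2\ell}$, then every such $\psi$ satisfies
\begin{equation}\label{e:stable}
\|\psi\|_y\le2\e^{-m\ell}\|\psi\|_{\La_\ell(y)} .
\end{equation}

\begin{lem}\label{l:alt}
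Let $x\in\ZZ^d$ and let $k$ be large. With probability at least $1-\e^{-L_{k-1}/2}$, every $E'\in I$ has one of the following properties.
\begin{enumerate}[(a)]
\item All solutions at $E'$ satisfy $\|\psi\|_x\le\e^{-mL_{k+1}/4}\|\psi\|_{\La_{2M_k}(x)}$.
\item All solutions at $E'$ satisfy $\|\psi\|_y\le\e^{-m|x-y|/5}\|\psi\|_{\La_{2|x-y|}(x)}$ whenever $4M_k\le|x-y|\le4M_{k+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\ell=L_k$, $L=L_{k+1}$ and $M=M_k$. Take a grid of mesh $\e^{-2L}$ in $I$. By Lemma \ref{l:msa} and independence, the following holds outside an event of probability $C\e^{2L}((2M+1)^d\e^{-\ell})^L\le\e^{-L}$. At each grid energy, the sites of $\La_M(x)$ which are not $(L,m)$-good are covered by $L$ cubes $\La_{3L}(y)$.

Given $E'$, there is then $r\le M-3$ such that all sites of $\partial\La_r(x)$ are good at the nearest grid energy. By \eqref{e:comm} and \eqref{e:stable},
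\[
\|(H_\omega-E')\eta_{\La_r(x)}\psi\|\le\e^{-mL/2}\|\psi\|_{\La_{2M}(x)} .
\]
If (a) fails, $E'$ is therefore within $\e^{-mL/4}\le\e^{-2\ell}$ of a Dirichlet eigenvalue of $H_\omega$ on $\La_M(x)$. The same holds with the eigenvalue replaced by the nearest point of $I$.

There are at most $CM^d$ such points. They are independent of the variables which decide the $(\ell,m)$-goodness of the sites $z$ with $2M\le|z-x|\le6M_{k+1}$. By Lemma \ref{l:msa}, all these sites are good at all these points, outside an event of probability $\ell^C\e^{-L_{k-1}}$. Starting at $y$ and iterating \eqref{e:stable} $\lfloor|x-y|/2\ell\rfloor$ times gives (b).
\end{proof}

By the Borel--Cantelli lemma, almost surely the alternative holds for every $x$ and all large $k$. By \eqref{e:HS} and the generalized eigenfunction expansion \cite{KKS}, spectrally almost every $E'$ admits a non-zero solution with polynomially bounded $\|\psi\|_y$. Choose $x$ with $\|\psi\|_x\ne0$. Then (a) fails for large $k$, so (b) holds and $\psi$ decays exponentially. Hence the spectrum in $I$ is pure point. Moreover (b) holds for all solutions at $E'$. So all eigenfunctions at $E'$ have half of their mass in one fixed cube, and \eqref{e:HS} bounds the multiplicity. This proves (L1).

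For (L2) let $4M_k\le|x-y|\le4M_{k+1}$. Denote the eigenprojections by $P_{\{E'\}}$ and put
\[
w(E')=\sum_z(1+|z-x|)^{-2d}\|\chi_zP_{\{E'\}}\|_2^2.
\]
By \eqref{e:HS}, $\sum_{E'\in I}w(E')\le C$. On the event of Lemma \ref{l:alt}, apply (a) or (b) to an orthonormal basis of the eigenspace. This gives
\[
\|\chi_xP_{\{E'\}}\|_2\,\|\chi_yP_{\{E'\}}\|_2\le C|x-y|^{2d}\e^{-mL_{k+1}/4}w(E').
\]
Sum over $E'\in I$, and use \eqref{e:HS} on the complementary event. Since $|x-y|\le4L_{k-1}^{3\alpha^3}$, we obtain (L2). \qed

\section{Initial scale estimate and proof of Theorem \ref{t:main}}\label{s:initial}

Let $H_b=-\partial_1^2+(-i\partial_2-bx_1)^2$ on $L^2(\RR^2)$, and let $\mathcal H_n=\ker(H_b-E_n)$. Constants may now depend on $n$ and $u$ as well. We use the following case of the spectral inequality in \cite{PT}. Let $r\ge1$, and let a measurable set $\mathcal S$ occupy at least a fraction $c_0>0$ of every axis-parallel square of side $r$. Then
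\begin{equation}\label{e:PT}
\|\psi\|\le\e^{Cr^2}\|\psi\|_{L^2(\mathcal S)}\qquad(\psi\in\mathcal H_n),\qquad C=C(b,n,c_0).
\end{equation}

\subsection{A Combes--Thomas estimate at a Landau level}
The point of the next lemma is that the decay rate does not depend on $a$.

\begin{lem}\label{l:CT}
Let $\sigma=\pm1$ and $\|U\|_\infty<2b$, or let $\sigma=1$ and $n=0$. Let $a>0$, and let $\ell$ be large depending on $a$. Suppose that $V=\sum_jv_ju_j$, with $v_j\in[0,1]$, satisfies
\begin{equation}\label{e:lift}
\|\psi\|\le\ell^a\|V^{1/2}\psi\|\qquad(\psi\in\mathcal H_n).
\end{equation}
Then $H_b+\sigma V-E_n$ is invertible, and
\[
\|\chi_x(H_b+\sigma V-E_n)^{-1}\chi_y\|\le C\ell^{2a}\exp(-\ell^{-1/4}|x-y|).
\]
\end{lem}

\begin{proof}
Let $\Phi$ be the real normalized eigenfunction of $-\partial_s^2+b^2s^2$ with eigenvalue $E_n$. For real $\kappa$ with $|\kappa|\le\ell^{-1/4}$ define $J_\kappa\colon L^2(\RR)\to L^2(\RR^2)$ by
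\[
(J_\kappa f)(x)=(2\pi)^{-1/2}\int\e^{i\xi x_2}f(\xi)\,\e^{\kappa(x_1-\xi/b)}\Phi(x_1-\xi/b)\,d\xi .
\]
Then $J_0$ is an isometry onto $\mathcal H_n$. Put $v=V^{1/2}$.

\emph{Step 1.} We show that
\begin{equation}\label{e:bern}
\|v(J_\kappa-J_0)f\|\le C_a\ell^{-1/8}\|vJ_0f\| .
\end{equation}
The function $\psi=J_0f$ extends to an entire function on $\CC^2$. For $j\in\ZZ^2$ put
\[
\psi_j(z)=\e^{-ibj_1z_2}\psi(j+z),\qquad s_j(r)=\sup_{|z|\le r}|\psi_j(z)|.
\]
For $y\in\RR^2$, Plancherel's theorem gives
\[
\int\e^{2bx_1y_2}|\psi(x+iy)|^2\,dx=\|f\|^2\int\e^{2bsy_2}|\Phi(s+iy_1)|^2\,ds .
\]
With the mean value inequality this implies $\sum_js_j(r)^2\le C_r\|f\|^2$ for every $r$. Furthermore
\[
(J_\kappa f)(j+x)=\e^{ibj_1x_2}\e^{\kappa x_1}\psi_j(x_1,x_2+i\kappa/b).
\]
By Cauchy's estimate, $|(J_\kappa-J_0)f|\le C|\kappa|s_j(r_1)$ on $\supp u_j$, where $r_1=\delta^{-1}+2$.

There is $C_1=C_1(\delta)\ge2$ such that every polynomial $P$ of degree less than $k$ satisfies
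\[
\sup_{|z|\le r_1}|P|\le C_1^k\|P\|_{L^2(B(0,\delta))}.
\]
This follows by expanding $P$ in Legendre polynomials on a square inside $B(0,\delta)$. For $r\ge2r_1$, the Taylor polynomial of $\psi_j$ of degree $k-1$ approximates $\psi_j$ on $\{|z|\le r_1\}$ up to $2(r_1/r)^ks_j(r)$. Hence
\[
s_j(r_1)\le CC_1^k\big(\|\psi\|_{B(j,\delta)}+(r_1/r)^ks_j(r)\big).
\]
Square, multiply by $v_j$ and sum over $j$. By \eqref{e:lift},
\[
\|v(J_\kappa-J_0)f\|\le C|\kappa|C_1^k\big(1+C_r^{1/2}(r_1/r)^k\ell^a\big)\|vJ_0f\| .
\]
Choose $k=\lceil\log\ell/(8\log C_1)\rceil$ and $r=2r_1C_1^{8a}$. Then $(r_1/r)^k\le\ell^{-a}$, and \eqref{e:bern} follows.

\emph{Step 2.} Let $H_{b,\kappa}$ arise from $H_b$ by replacing $\partial_1$ with $\partial_1-\kappa$. This is the conjugate of $H_b$ by $\e^{\kappa x_1}$, and it has the same domain as $H_b$. A Fourier transform in $x_2$ reduces it to the conjugated harmonic oscillator. Hence its Riesz projection at $E_n$ is $J_\kappa J_{-\kappa}^*$, and its reduced resolvent $K_\kappa$ at $E_n$ is norm continuous at $\kappa=0$. We have $\|K_0\|\le1/(2b)$, and $K_0\ge0$ if $n=0$. So for large $\ell$
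\begin{equation}\label{e:coerc}
\operatorname{Re}(1+\sigma vK_\kappa v)\ge c>0 .
\end{equation}

Let $g=(H_{b,\kappa}+\sigma V-E_n)\phi$, $f=J_{-\kappa}^*\phi$ and $w=v\phi$. Applying $K_\kappa$ and $J_{-\kappa}^*$ to the equation gives
\begin{equation}\label{e:fesh}
\phi=J_\kappa f+K_\kappa(g-\sigma vw),\qquad J_{-\kappa}^*vw=\sigma J_{-\kappa}^*g .
\end{equation}
In particular $(1+\sigma vK_\kappa v)w=vJ_\kappa f+vK_\kappa g$. By \eqref{e:bern} and \eqref{e:lift} this implies
\[
\ell^{-a}\|f\|\le\|vJ_0f\|\le2\|vJ_\kappa f\|\le C(\|w\|+\|g\|).
\]
Take the scalar product of the same identity with $w$, and use \eqref{e:coerc}. Replace $J_\kappa$ by $J_{-\kappa}$ by means of \eqref{e:bern}, and use the second equation in \eqref{e:fesh}. We get
\[
c\|w\|^2\le C\|g\|\|f\|+2C_a\ell^{-1/8}\|w\|\|vJ_0f\|+C\|w\|\|g\| .
\]
For large $\ell$ the last two displays give $\|w\|\le C\ell^a\|g\|$ and $\|f\|\le C\ell^{2a}\|g\|$. By \eqref{e:fesh}, $\|\phi\|\le C\ell^{2a}\|g\|$.

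Taking adjoints replaces $\kappa$ by $-\kappa$. So $H_{b,\kappa}+\sigma V-E_n$ has an inverse of norm at most $C\ell^{2a}$. By unitary equivalence this holds on the strip $|\operatorname{Re}\kappa|\le\ell^{-1/4}$. Analytic continuation from imaginary $\kappa$, as in the usual Combes--Thomas argument, gives the asserted decay in the $x_1$ direction. A rotation by $\pi/2$ and a change of gauge give it in the $x_2$ direction.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
We verify the hypothesis of Theorem \ref{t:crit} for $L_0=\ell$ large. Fix a site $x$.

\emph{Cases \textup{(a)} and \textup{(b)}.} Write $H_\omega-E_*=H_b+\sigma V-E_n$. Here $\sigma=1$ and $v_j=\omega_j$ in case (a), while $\sigma=-1$ and $v_j=1-\omega_j$ in case (b). By \eqref{e:rho}, $\PP(v_j\ge\rho)\ge\rho$.

Divide $\ZZ^2$ into blocks of even side $r$. With probability at least $1-\e^{-cr^2}$, a given block contains at least $\rho r^2/2$ sites $j\notin(2\ZZ)^2$ with $v_j\ge\rho$. Take $r^2$ comparable to a large multiple of $\log\ell$. Then with probability at least $1-\ell^{-p}$ all blocks meeting $\La_{2\ell}(x)$ have this property. This event does not involve the even sites.

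On the other blocks set $v_j=1$, which does not change the operator on $\La_\ell(x)$. Now $V\ge\rho\delta$ on a fixed fraction of every square of side $2r$, whatever the values on $(2\ZZ)^2$ are. By \eqref{e:PT}, condition \eqref{e:lift} holds with an exponent $a$ independent of $\ell$. For the modified operator $H$, Lemma \ref{l:CT} gives
\begin{equation}\label{e:init}
\|\chi_x(H-E_*)^{-1}\chi_y\|\le\ell^C\exp(-\ell^{-1/4}|x-y|).
\end{equation}

\emph{Case \textup{(c)}.} Let $r$ be comparable to a large multiple of $\log\ell$, and set $\omega_j=1$ outside $\La_{2\ell}(x)$. With probability at least $1-\ell^{-p}$, every vertical segment of $r$ sites with odd $j_1$ contains a site with $\omega_j\ge\rho$. Let $\mathcal S\subset\RR^2$ be the union of the discs of radius $\delta/2$ around these columns, and let $V$ be the potential. The Poincar\'e inequality in $x_3$ gives
\[
-\partial_3^2+V\ge cr^{-2}\chi_{\mathcal S\times\RR}.
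\]
By \eqref{e:PT} and the gap above $b$ we have $H_b-b+\chi_{\mathcal S}\ge c$. Hence $H-b\ge cr^{-2}$. Conjugation by $\e^{\kappa x_i}$ lowers the real part by $\kappa^2$, so \eqref{e:init} holds again.

\emph{Conclusion.} Apply \eqref{e:init} to $(H-E_*)\eta_{\La_{\ell-2}(x)}\phi$ and use \eqref{e:comm}. This gives
\[
\|\phi\|_x\le\ell^C\big(\e^{-\ell^{3/4}}\|\phi\|_{\La_\ell(x)}+\|(H-E_*)\phi\|_{\La_\ell(x)}\big).
\]
Thus $x$ is $(\ell,\ell^{-1/2})$-good at every $E$ with $|E-E_*|\le\e^{-\ell}$, for all values on the even sites. Theorem \ref{t:crit} applies to this interval. \qed

\section{Proof of Theorem \ref{t:ucp}}\label{s:ucpproof}

\subsection{Choice of a layer}
For $0\le i\le R^2$ put $X_i=X^{+2R^2i}$ and $a_i=\|\psi\|^2_{X_i}$. We may assume $a_0>\exp(-2^R)a_{R^2}$. Then $g_i=\log(a_i/a_0)$ lies in $[0,2^R]$. There is $i<R^2$ with
\begin{equation}\label{e:dom}
g_{i+1}\le g_i+1+g_i/R .
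\end{equation}
Otherwise $g_i+R$ would grow by a factor $1+1/R$ at each step, and $g_{R^2}+R$ would exceed $R\,2^R$. Fix such an $i$ and put $s=R^5+g_i/(2R)$.

\subsection{Dominating and weak boxes}
Consider the sites $z\in F\cap X_i^{+R}$. The cubes $\La_R(z)$ cover $X_i$, and the cubes $\La_{R^2}(z)$ lie in $X_{i+1}$. Following \cite{RV}, call $z$ \emph{dominating} if
\[
\|\psi\|_{\La_R(z)}\ge2\e^{-s}\|\psi\|_{\La_{R^2}(z)},
\]
and \emph{weak} otherwise. By \eqref{e:dom},
\[
\sum_{z\text{ weak}}\|\psi\|^2_{\La_R(z)}\le4\e^{-2s}(2R^2+1)^da_{i+1}\le4\e^{1-2R^5}(2R^2+1)^da_i\le\tfrac12a_i .
\]
At a dominating site the last term in Lemma \ref{l:local} can be absorbed. Hence
\[
\tfrac12a_i\le\sum_{z\text{ dominating}}\|\psi\|^2_{\La_R(z)}\le4\e^{2R^6+g_i}\sum_{z\in F\cap\hat X}\|\psi\|^2_{B(z,\delta)} .
\]
Since $a_i=\e^{g_i}a_0$, the factor $\e^{g_i}$ cancels and the theorem follows. \qed

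\appendix
\section{Proof of the local unique continuation estimate}

We use the Carleman estimate of \cite{EV}, see also \cite{NRT}. There are $C_2=C_2(d)\ge1$ and a function $w$ on $B(0,1)$, with $\|y\|/C_2\le w(y)\le\|y\|$ in the Euclidean norm, such that
\[
s\|w^{1/2-s}\nabla f\|^2+s^3\|w^{-1/2-s}f\|^2\le C_2\|w^{1-s}\Delta f\|^2
\]
for all $s\ge C_2$ and all $f\in H^2$ with compact support in $B(0,1)\setminus\{0\}$.

\begin{proof}[Proof of Lemma \ref{l:local}]
Put $r=4\e^2C_2\sqrt d\,R$ and $g=(H-E)\psi$. After a translation and a change of gauge we have $z=0$ and $|A|\le Cr$ on $B(0,r)$. There
\[
|\Delta\psi|\le|g|+Cr|\nabla\psi|+Cr^2|\psi|.
\]
Let $\eta$ be a cutoff which equals one for $\delta/(2r)\le\|y\|\le1/2$, is supported in $\delta/(4r)\le\|y\|\le3/4$, and has derivatives up to order two bounded by $Cr^2$. Put $f(y)=\eta(y)\psi(ry)$. Then $|\Delta f|$ is bounded by $Cr^2|\nabla f|+Cr^4|f|+r^2\eta|g(ry)|$ plus terms supported on $\supp\nabla\eta$.

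Since $w\le1$ and $s\ge R^5$, the first two terms are absorbed by the left side of the Carleman estimate. We have $w^{1-s}\le(Cr)^s$ on $\supp\eta$, and $w^{1-s}\le(2C_2)^{s-1}$ on the outer component of $\supp\nabla\eta$. Estimating $\nabla\psi$ on both components by the Caccioppoli inequality, we obtain
\[
\|w^{1-s}f\|\le r^C\Big((Cr)^s\big(\|\psi\|_{B(0,\delta)}+\|g\|_{B(0,r)}\big)+(2C_2)^{s-1}\|\psi\|_{B(0,r)}\Big).
\]
If $ry$ lies in the cube $\La_R$ but not in $B(0,\delta)$, then $\eta(y)=1$ and $w(y)^{1-s}\ge(2\e^2C_2)^{s-1}$. Hence
\[
\|\psi\|_{\La_R}\le r^C(Cr)^s\big(\|\psi\|_{B(0,\delta)}+\|g\|_{B(0,r)}\big)+r^C\e^{-2s}\|\psi\|_{B(0,r)} .
\]
For large $R$ this implies the lemma.
\end{proof}

\end{document}
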